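\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor={blue}]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\hN}{\widehat N}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\swapnumbers
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Proposition}[Thm]{Proposition}
\renewcommand{\theenumi}{\roman{enumi}}

\title{Hyperbolic groups and Anosov geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

This paper is about the groups which occur inside the fundamental group
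of a closed Riemannian manifold with Anosov geodesic flow. We show that
every torsion-free hyperbolic group occurs, and that it is carried by a
strictly convex domain.

Negative curvature cannot give such a statement, because some hyperbolic
groups fix a point in each of their isometric actions on Hadamard
manifolds. We obtain hyperbolicity from a uniform lower bound for the
second variation of the action, which is the point of view of Contreras
and Offin~\cite{CO}. The bound is easier to arrange for Finsler metrics.
We construct those first, and then make the metric Riemannian by adding
dimensions.

\subsection{Riemannian metrics.}\quad

Let $N$ be a compact connected Riemannian manifold, possibly with
boundary. Metrics are $C^\infty$ and geodesics have unit speed. Write
$N=\{\psi\le0\}$, where $d\psi\ne0$ on $\partial N=\{\psi=0\}$. The
boundary is {\it strictly convex} if $(\psi\circ\gamma)''>0$ whenever a
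geodesic $\gamma$ is tangent to it. The {\it trapped set} consists of the
unit vectors whose geodesics stay in $N$ for all time. It is a compact
invariant set of the geodesic flow. It is {\it hyperbolic} if, over it,
the flow direction has an invariant complement $E^s\oplus E^u$, where
$E^s$ is exponentially contracted in the future and $E^u$ in the past. A
closed manifold with this property is called {\it Anosov}. Hyperbolicity
of a group is meant in the sense of Gromov.

\begin{MainThm}\label{TA}\quad

Let $\Gamma$ be a torsion-free hyperbolic group. In every sufficiently
large dimension there is a compact Riemannian manifold $N$ with
$\pi_1(N)\cong\Gamma$ which has strictly convex boundary, no conjugate
points and a hyperbolic trapped set.
\end{MainThm}

Thus $\Gamma$ acts freely and cocompactly on a space, the universal cover
of $N$, in which two points are joined by exactly one geodesic. For a
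general hyperbolic group the nearest substitutes we know are the flow
space of Mineyev~\cite{Mi} and the convex bicombings of Descombes and
Lang~\cite{DL}, neither of which is smooth.

\begin{MainThm}\label{TB}\quad

The manifold $N$ in Theorem~\ref{TA} can be chosen to be a domain in a
closed Anosov manifold $M$, and its universal cover embeds in that of $M$
preserving distances.

Consequently, a group is isomorphic to a quasiconvex subgroup of the
fundamental group of a closed Anosov manifold if and only if it is
torsion-free and hyperbolic.
\end{MainThm}

Klingenberg~\cite{Kl} proved that Anosov manifolds have no conjugate
points and share the basic topological properties of negatively curved
ones; see also~\cite{AM}. Their fundamental groups are
hyperbolic~\cite{Ru}. By Theorem~\ref{TB}, a property which passes to
subgroups, such as residual finiteness, holds for all these fundamental
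groups if and only if it holds for all torsion-free hyperbolic groups.

There are non-trivial torsion-free hyperbolic groups all of whose
isometric actions on Hadamard manifolds have a fixed point
(Gromov~\cite{Gr}, Naor and Silberman~\cite{NS}). They give the following
special case.

\begin{MainCor}\label{CC}\quad

In every sufficiently large dimension there is a closed Anosov manifold
none of whose finite covers is homotopy equivalent to a complete manifold
of non-positive sectional curvature.
\end{MainCor}

Whether every Anosov manifold carries a negatively curved metric is a
problem listed by Burns and Matveev~\cite[\S4.1]{BM}. The Anosov metrics
of Eberlein~\cite{Eb} and Gulliver~\cite{Gu} are not negatively curved,
but they live on manifolds which do carry such metrics. A closed
3-manifold without conjugate points and without metrics of non-positive
curvature was recently constructed in~\cite{OA}. By geometrization it has
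no Anosov metric.

Our dimensions are large and we do not estimate them. Anosov extensions
were constructed by Chen, Erchenko and Gogolev~\cite{CEG} for spherical
boundaries, and under weaker assumptions by Guedes Bonthonneau~\cite{GB}.
To go from Theorem~\ref{TA} to Theorem~\ref{TB} we combine their idea of a
rapidly expanding collar with the hyperbolization of Ontaneda~\cite{On}.

\subsection{Finsler metrics.}\quad

A {\it Finsler metric} is a function $F:TN\to\R$, positive and smooth off
the zero section, such that $F(x,tv)=|t|\,F(x,v)$ and such that
$L=\frac12F^2$ has positive definite $L_{vv}$. Let $\gamma:[0,T]\to N$ be a
geodesic, with momentum $p=L_v(\gamma,\dot\gamma)$. A vector field $\xi$
along $\gamma$ is {\it normal} if $p\cdot\xi\equiv0$. If $\xi$ vanishes at
the endpoints, the {\it index form} $I(\xi)$ is the second variation of
$\int L\,dt$ in the direction $\xi$. We call $F$ {\it coercive} if there
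is $a>0$ such that
$$
I(\xi)\ge a\,\|\xi\|^2_{H^1}:=a\int_0^T\big(|\xi|^2+|\dot\xi|^2\big)\,dt
$$
for all geodesic segments in $N$ and all normal fields vanishing at their
endpoints. Norms and covariant derivatives refer to any auxiliary
Riemannian metric. Theorem~\ref{TA} rests on the next two results.

\begin{MainThm}\label{TD}\quad

Every torsion-free hyperbolic group is the fundamental group of a compact
manifold with a coercive Finsler metric and strictly convex boundary.
\end{MainThm}

\begin{MainThm}\label{TE}\quad

Let $N$ be a compact manifold with a coercive Finsler metric and strictly
convex boundary. For all large $k$, the product of $N$ with a $k$-disc,
with its corners rounded, has a coercive Riemannian metric with strictly
convex boundary.
\end{MainThm}

For Theorem~\ref{TD} we let $\Gamma$ act on a uniformly convex cone in a
Banach space, and approximate the Hilbert metric of the cone in finite
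dimensions. The model is the theory of linear groups acting on convex
projective domains, due to Benoist~\cite{Be} and to Danciger, Gu\'eritaud
and Kassel~\cite{DGK}. The Banach space is a twisted version of the
$\ell^q$ spaces, with $q$ large, which were attached to hyperbolic groups
by Bourdon and Pajot~\cite{BP} and by Yu~\cite{Yu}.

Throughout, $c$ and $C$ are positive constants which may change from line
to line.

\section{The index form.}

For a path $x(t)$ and a field $\xi$ along it, let
$\cQ_{(x,\dot x)}(\xi,\dot\xi)$ be the second derivative at $s=0$ of
$L(x_s,\dot x_s)$, where $x_s=\exp(s\xi)$ for the auxiliary metric. Along
a geodesic write $\xi=\xi^\perp+\sigma\dot\gamma$ with $\sigma=p\cdot\xi$.
Then $I(\xi)=I(\xi^\perp)+\int\dot\sigma^2$. So coercivity is equivalent to
\begin{equation}\label{coer}
\int_0^T\big[\cQ_{(\gamma,\dot\gamma)}(\xi,\dot\xi)+(p\cdot\xi)^2\big]\,dt
\ge a\,\|\xi\|^2_{H^1}
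\end{equation}
for some $a>0$ and all fields vanishing at the endpoints.

Suppose that $\partial N$ is strictly convex. Replacing $\psi$ by
$e^{k\psi}-1$, with $k$ large, we have $(\psi\circ\gamma)''>0$ for all
geodesics near $\partial N$. The domains $\{\psi\le-t\}$, $t>0$ small, are
strictly convex and diffeomorphic to $N$. Hence a coercive metric may
always be assumed coercive on a neighbourhood of $N$.

\begin{Proposition}\label{stab}
Let $F$ be coercive on a neighbourhood of $N$. There are $a,C,\e>0$ with
the following property. Let $x:[0,T]\to N$ be a path whose restriction to
each interval of length at most $1/\e$ is $\e$-close in $C^1$ to a
geodesic, and let $p=L_v(x,\dot x)$. Then every field $\xi$ along $x$
satisfies
\begin{equation}\label{free}
\int_0^T\big[\cQ_{(x,\dot x)}(\xi,\dot\xi)+(p\cdot\xi)^2\big]\,dt
\ge a\,\|\xi\|^2_{H^1}-C\big(|\xi(0)|^2+|\xi(T)|^2\big).
\end{equation}
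In particular, Finsler metrics $C^2$-close to $F$ are coercive on $N$.
\end{Proposition}

\begin{proof}
If $x$ is a geodesic close to $N$, prolong it at both ends by a fixed short
time, extend $\xi$ linearly to zero, and apply \eqref{coer}. This gives
\eqref{free} with constants independent of $T$. Fix $T_0$. By continuity,
if $\e$ is small then \eqref{free} holds, with $a/2$ and $2C$, for the
paths in the statement which have $T\le T_0$.

For longer paths choose functions $\chi_j$, supported in intervals of
length $T_0$, with $\sum\chi_j^2=1$ and $\sum\dot\chi_j^2\le C/T_0^2$.
Since $\sum\chi_j\dot\chi_j=0$, the integrands for the fields $\chi_j\xi$
add up to the integrand for $\xi$ plus $O(T_0^{-2})|\xi|^2$. Also
$\sum\|\chi_j\xi\|^2_{H^1}\ge\|\xi\|^2_{H^1}$. It is enough to take $T_0$
large.
\end{proof}

\section{An invariant cone.}

Theorem~\ref{TD} is clear for the trivial group and for $\mathbb Z$: take
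a convex neighbourhood of a point or of a simple closed geodesic in a
hyperbolic surface. So let $\Gamma$ be non-elementary, and fix a Cayley
graph. We use an invariant metric $d$ on $\Gamma$, quasi-isometric to the
word metric, whose Gromov products
$(x|z)_y=\frac12[d(x,y)+d(z,y)-d(x,z)]$ satisfy
\begin{equation}\label{strong}
e^{-(x|z')_y}\le e^{-(x|z)_y}+e^{-(z|z')_y}.
\end{equation}
A multiple of a Green metric has this property (Nica and
\v Spakula~\cite{NSp}). Moreover $d(x,z)+d(z,y)\le d(x,y)+C$ when $z$ lies
on a geodesic $[x,y]$ of the Cayley graph~\cite{BHM}. Fix $q\ge2$ such that
$\sum_x e^{-q\,d(e,x)/4}<\infty$.

Put $\ell_g(x)=e^{d(g,x)/2}$. For $\phi:\Gamma\to\R$ and an oriented edge
$(x,x')$ let
$$
\partial_g\phi(x,x')=\ell_g(x)\Big[\frac{\phi(x')}{\ell_g(x')}
-\frac{\phi(x)}{\ell_g(x)}\Big],
\qquad
\|\phi\|_g^q=|\phi(g)|^q+\sum_{(x,x')}|\partial_g\phi(x,x')|^q .
$$
Summing along a geodesic gives
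\begin{equation}\label{tail}
\Big|\frac{\phi(y)}{\ell_g(y)}-\frac{\phi(x)}{\ell_g(x)}\Big|
\le\frac{C\,\|\phi\|_g}{\ell_g(x)}\quad\text{for }x\in[g,y],
\qquad |\phi(y)|\le C\,\ell_g(y)\,\|\phi\|_g .
\end{equation}

\begin{Lemma}\label{hardy}
For all $g,y\in\Gamma$ we have
$\|\phi\|_y\le C\big(\|\phi\|_g+|\phi(y)|\big)$.
\end{Lemma}

\begin{proof}
For an edge $(x,x')$ the products $(g|x')_x$ and $(y|x')_x$ are bounded.
By \eqref{strong} they differ by at most $Ce^{-(g|y)_x}$. Therefore
$$
|\partial_y\phi(x,x')-\partial_g\phi(x,x')|
=|\phi(x')|\,\Big|\frac{\ell_y(x)}{\ell_y(x')}-\frac{\ell_g(x)}{\ell_g(x')}\Big|
\le C\,|\phi(x')|\,e^{-(g|y)_{x'}} .
$$
We must bound the $\ell^q$ norm of the right side. Let
$g=x_0,\dots,x_n=y$ be a geodesic. Then
$$
\phi(x_i)=\frac{\ell_g(x_i)}{\ell_g(y)}\,\phi(y)
-\sum_{j\ge i}\frac{\ell_g(x_i)}{\ell_g(x_j)}\,\partial_g\phi(x_j,x_{j+1}).
$$
The coefficients decay exponentially in $n-i$ and in $j-i$. So the $\ell^q$
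norm of the sequence $\phi(x_i)$ is at most $C(\|\phi\|_g+|\phi(y)|)$. The
sequence
$$
G_i=\sup_{(z,z')}|\partial_g\phi(z,z')|\;e^{-d(x_i,z)/4}
$$
has $\ell^q$ norm at most $C\|\phi\|_g$.

Given $x$, let $x_i$ be a nearest point of the geodesic and let
$h=d(x,x_i)$. By hyperbolicity $(g|y)_x=h+O(1)$, and
$d(g,z)=d(g,x_i)+d(x_i,z)+O(1)$ for $z\in[x_i,x]$. Summing along $[x_i,x]$
we get
$$
|\phi(x)|\,e^{-(g|y)_x}\le C\,e^{-h/2}\big(|\phi(x_i)|+G_i\big).
$$
Take $q$-th powers and sum over $x$, first with $i$ fixed.
\end{proof}

So all the norms $\|\cdot\|_g$ are equivalent. They define a Banach space,
isometric to a closed subspace of $\ell^q$, on which $\Gamma$ acts by
translation, permuting the norms. Let $V$ be its dual, with the dual norms,
again written $\|\cdot\|_g$. The space $V$ is a quotient of $\ell^{q'}$,
where $q'\in(1,2]$ is the conjugate exponent. Hence it is separable and
reflexive, and it inherits from $\ell^{q'}$ the inequality (see~\cite{BCL})
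\begin{equation}\label{uc}
\big\|\tfrac{v+v'}2\big\|_g^2+(q'-1)\big\|\tfrac{v-v'}2\big\|_g^2
\le\tfrac12\big(\|v\|_g^2+\|v'\|_g^2\big).
\end{equation}

Let $\delta_x\in V$ be the evaluation at $x$. For $v\in V$ write
$v(z)=\langle v,\ell_z\rangle$, so that $|v(z)|\le\|v\|_z$. The dual form of
Lemma~\ref{hardy} is that every $v\in V$ can be written as
\begin{equation}\label{split}
v=s\,\delta_y+v',\qquad |s|+\|v'\|_g\le C\,\|v\|_y .
\end{equation}
With \eqref{tail} this gives $\|v\|_g\le C\,\ell_g(y)\,\|v\|_y$.

Let $\cK\subset V$ be the closed convex cone generated by the $\delta_x$.
Its slice $\cK_g=\{f\in\cK\,|\,f(g)=1\}$ is the closed convex hull of the
vectors $\delta_x/\ell_g(x)$. By \eqref{tail} these form a totally bounded
set. Hence $\cK_g$ is {\it compact}.

\begin{Lemma}\label{centre}
There is $R$ such that, if $f\in\cK$ and $f(z)\ge\frac12f(y)>0$ whenever
$d(y,z)\le R$, then $f(z)\ge c\,\ell_y(z)\,f(y)$ for all $z$.
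\end{Lemma}

\begin{proof}
Multiplying \eqref{strong} by $\ell_y(x)$ gives, for $f=\delta_x$ and hence
for all $f\in\cK$,
$$
\frac{f(z')}{\ell_y(z')}\le\frac{f(z)}{\ell_y(z)}+e^{-(z|z')_y}f(y).
$$
If $d(y,z)>R$, take $z'\in[y,z]$ with $R-C\le d(y,z')\le R$. The left side
is at least $\frac12e^{-R/2}f(y)$, and the last term is at most
$Ce^{-R}f(y)$.
\end{proof}

In this situation we call $y$ a {\it centre} of $f$. Two centres of $f$ are
at bounded distance.

\begin{Proposition}\label{cone}
There is a closed convex $\Gamma$-invariant cone $\cC\supset\cK$ such that
for all $g\in\Gamma$:
\begin{enumerate}
\item\label{c1} $\|v\|_g\le C\,v(g)$ for $v\in\cC$.
\item\label{c2} If $g$ is a centre of $f\in\cK$, then $\cC$ contains the
$\|\cdot\|_g$-ball of radius $c\,f(g)$ about $f$.
\item\label{c3} If $\alpha\in V^*$ is non-negative on $\cC$ and vanishes at
$v\in\cC\setminus\{0\}$, then
$$
\alpha(v')\,\|v'\|_g\ge c\,\|\alpha\|_g\,\dist_g(v',\R v)^2
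\qquad\text{for all }v'\in\cC .
$$
\end{enumerate}
\end{Proposition}

\begin{proof}
We begin with a remark. Suppose that $\|m\|_y\le C$ and
$m(z)\ge c\,\ell_y(z)$ for all $z$. Then for any $h\in V$ and $g\in\Gamma$
there is $t\in\R$ with
\begin{equation}\label{mod}
|t|+\|h-t\,m\|_g\le C\,\|h\|_y .
\end{equation}
If $d(y,g)$ is bounded take $t=0$. Otherwise decompose both $h$ and $m$ as
in \eqref{split}. Evaluation at $g$ shows that the coefficient of
$\delta_y$ in $m$ is bounded below. Let $t$ be the ratio of the two
coefficients.

Let $\eta>0$ be small and $A=1+\max_{\cK_g}\|\cdot\|_g$. Let $\cC_g$ be the
closed cone over
$$
\Big\{\,v\;\Big|\;v(g)=1,\quad
\dist_g(v,\cK_g)+\frac{\eta}{2A^2}\,\|v\|_g^2\le\eta\,\Big\},
$$
and let $\cC=\bigcap_g\cC_g$. Item \eqref{c1} is clear. The cone $\cC_g$
contains the $\|\cdot\|_g$-ball of radius $c\,\eta f(g)$ about each
$f\in\cK$.

Let $f\in\cK_y$ have centre $y$, and let $\|h\|_y\le2\eta$. By \eqref{mod},
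$f+h=(1+t)f+h'$ with $|t|+\|h'\|_g\le C\eta$. Since $f(g)\ge c\,\ell_y(g)$,
there is $R_1$ such that
\begin{equation}\label{far}
f+h\in\cC_g\qquad\text{whenever }d(y,g)\ge R_1 .
\end{equation}
The norms for the remaining $g$ are uniformly equivalent to $\|\cdot\|_y$.
This proves \eqref{c2}.

Now let $m\pm\Delta\in\cC$, where $m\ne0$, and suppose that $z\mapsto m(z)$
has a minimum at $y$. Then $m/m(y)=f+h$ with $f\in\cK_y$ and
$\|h\|_y\le\eta$, so that $|h(z)|\le C\eta\,\ell_y(z)$. If $\eta$ is small,
it follows that $y$ is a centre of $f$ and that
\begin{equation}\label{mz}
c\,\ell_y(z)\,m(y)\le m(z)\le C\,\ell_y(z)\,m(y).
\end{equation}
We now fix $\eta$. Let $D=\dist_y(\Delta,\R m)$; by \eqref{c1},
$D\le C\,m(y)$. We claim that
\begin{equation}\label{ball}
\cC\text{ contains the $\|\cdot\|_y$-ball of radius $c\,D^2/m(y)$ about }m .
\end{equation}
By \eqref{far} we need only consider the cones $\cC_g$ with $d(y,g)<R_1$.
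Normalize $m(g)=1$ and write $m\pm\Delta=(1\pm t)v_\pm$ with $v_\pm(g)=1$.
Then $\Delta-tm=\frac12(1-t^2)(v_+-v_-)$. By \eqref{uc}, the Lipschitz
convex function which defines $\cC_g$ is at most
$\eta-c(1-t^2)\|v_+-v_-\|_g^2\le\eta-c\|\Delta-tm\|_g^2$ at $m$. This gives
\eqref{ball}.

Finally let $g$ be arbitrary, with $m(g)=1$ and $\Delta(g)=0$. By
\eqref{mod} and \eqref{mz}, $\dist_g(\Delta,\R m)\le CD$, and hence
$\|\Delta\|_g\le CD$. Also $\|\delta_g\|_y\le C\ell_y(g)\le C/m(y)$. So
\eqref{ball} gives
$$
m-c\,\|\Delta\|_g^2\,\delta_g\in\cC .
$$
This also holds when $m$ has no minimum: replace $m$ by $m+t\delta_g$ and
let $t\to0$. For \eqref{c3} normalize $v(g)=v'(g)=1$, take
$m+\Delta=v'$ and $m-\Delta=v$, and apply $\alpha$. We get
$\alpha(v')\ge c\,\|v'-v\|_g^2\,\alpha(\delta_g)$, and
$\alpha(\delta_g)\ge c\,\|\alpha\|_g$ by \eqref{c2}.
\end{proof}

\section{The Finsler case.}

The sets $\{h\,|\,f\pm h\in\cC\}$ are the unit balls of an invariant norm
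on $V$ at the points $f$. Modulo scaling this is the Hilbert metric of
$\cC$. We replace $V$ by a vector bundle of finite rank, and enlarge these
balls by $\e$. In this section constants depend neither on $\e$ nor on the
function $U$ introduced below.

\subsection{The manifold.}\quad

Let $\phi_0=\ell_e,\phi_1,\phi_2,\dots$ be dense in the unit ball of
$(V^*,\|\cdot\|_e)$. The {\it coordinates} of $v\in V$ are the numbers
$v(z,n)=\langle v,z\phi_n\rangle$. They separate points,
$v(z,0)=v(z)$, and $|v(z,n)|\le C\ell_g(z)\|v\|_g$.

Let $\cK^\circ$ be the set of $f\in\cK$ which have a centre. These are the
$f$ for which $z\mapsto f(z)$ is proper, so $\cK^\circ$ is convex. By
Lemma~\ref{centre} the action of $\Gamma$ on $\cK^\circ/\R_+$ is proper and
cocompact. It is free because $\Gamma$ has no torsion.

Choose finitely many smooth functions $\rho_j\ge0$, each of finitely many
ratios $v(z,n)/v(e)$, whose translates have no common zero on $\cK^\circ$.
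We can take their supports in $\cK_e$ to be small and to consist of vectors
with centre $e$. The sums $\sum_g\rho_j(g^{-1}v)$, divided by their total,
map $\cK^\circ/(\R_+\times\Gamma)$ to the nerve of the resulting cover,
inside a Euclidean space. As the supports are small, the $\Gamma$-covering
is induced from a covering of the nerve, and so from a covering
$\widetilde B\to B$ of an open neighbourhood of the nerve. We obtain an
equivariant, scale invariant map
$$
\Xi:\cK^\circ\to\widetilde B .
$$
Near each $f$ it is given by a smooth formula in boundedly many
coordinates, with $z$ near a centre of $f$.

Choose finitely many functions $\chi_i$, compactly supported in evenly
covered open sets of $B$, with $\sum\chi_i^2=1$ near the nerve. Choose a
sheet over each of these sets. For $b$ over the $i$-th set, let
$g_i=g_i(b)\in\Gamma$ carry the chosen sheet to the one containing $b$. The
$g_i(b)$ are at bounded distance from each other, and from the centres of
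$f$ when $b$ is near $\Xi(f)$. We write $\|\cdot\|$ for any of the norms
$\|\cdot\|_{g_i}$. Define weights
$$
\omega_b(z,n)=2^{-n}\sum_i\chi_i(b)^2\,e^{-K d(g_i,z)},
\qquad\text{where }\sum_z e^{(1-2K)\,d(e,z)}<\infty .
$$

Given a large $D$, let $W_i=\{(z,n)\,|\,d(g_i,z)\le D,\ n\le D\}$. Define
$W_i'$ in the same way with $D+C$, so that $W_i'\supset W_j$ for all $i,j$.
Translation by $g_i$ identifies $E=\bigoplus_i\R^{W_i'}$ with a fixed
Euclidean space. Define $\iota=\iota_b:\ell^2(\Gamma\times\mathbb N)\to E$
by $\iota(a)=(\chi_i\,a|_{W_i'})_i$, and give the trivial bundle
$B\times E$ the connection
$$
\nabla=d+\iota\,d\iota^*-d\iota\;\iota^*-\iota\,(d\log\omega)\,\iota^* .
$$
Its coefficients and their derivatives are bounded in operator norm,
independently of $D$. For $v\in V$, $w\in E$ and $(z,n)\in W_i$ put
$$
\Lambda_iv=\iota\big(\omega\,v|_{W_i}\big),
\qquad w(z,n)=(\iota^*w)(z,n)/\omega(z,n).
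$$
On $W_i$ we have $\iota^*\iota=1$ and $\iota^*d\iota=0$. It follows that
the sections $\Lambda_iv$ and the functionals $w\mapsto w(z,n)$ are
{\it parallel}, and that $(\Lambda_iv)(z,n)=v(z,n)$. In particular the
curvature $\Omega$ of $\nabla$ and its covariant derivative annihilate
$\Lambda_iV$. We have $|\Lambda_iv|\le C\|v\|$. Given $\e$, we choose
$D\ge1/\e$ so large that
\begin{equation}\label{LL}
|\Lambda_iv-\Lambda_jv|\le\e^{10}\,\|v\| .
\end{equation}

The formula for $\Xi$ makes sense on a conical neighbourhood, of fixed
size, of the points $(\Xi(f),\Lambda_if)\in\widetilde B\times E$,
$f\in\cK^\circ$. Let $\hN$ be the set of $(b,w)$ in this neighbourhood
with $b=\Xi(w)$. Since the coordinates are parallel, $\hN$ is a manifold,
and $\nabla w$ identifies its tangent spaces with $E$. For $J\in E$, the
{\it straight curve} from $(b,w)$ in the direction $J$ is $(b_s,w_s)$,
where $b_s=\Xi(w+sJ)$ and $w_s$ is the parallel transport of $w+sJ$ along
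$b_s$. If $|w|=1$ then $|\partial_sb|\le C|J|$ and
$|\partial_s^2b|\le C|J|^2$.

For $y\in E$ define
$$
\Phi(y)=\tfrac12\sum_i\chi_i^2\dist(y,\Lambda_i\cC)^2,
\qquad
\Psi(y)=\tfrac12\sum_i\chi_i^2\dist(y,\Lambda_i\cK)^2 .
$$
The cones $\Lambda_i\cC$, $\Lambda_i\cK$ are closed, by
\ref{cone}.\eqref{c1} and reflexivity. The functions $\Phi$, $\Psi$ are
$C^{1,1}$ in $(b,y)$, because a nearest point in a convex set depends in a
Lipschitz way on the point and on the Euclidean structure. From now on
$\Lambda$ stands for one $\Lambda_i$ with $\chi_i(b)^2\ge c$.

\begin{Lemma}\label{dist}
Let $(\cD,P)$ be $(\cC,\Phi)$ or $(\cK,\Psi)$. Let $|w|=1$, $|y|\le C$, and
write $y=\Lambda v+r$, where $\Lambda v$ is the nearest point of
$\Lambda\cD$ and $v\in\cD$. Evaluate $P$ on the parallel transport of
$y+sh$ along the straight curve in the direction $J$. Then at $s=0$
\begin{align*}
P&=\tfrac12|r|^2+O(\e^5),\\
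P'&=\langle r,h\rangle+O(|r|^2|J|)+O(\e^5)(|J|+|h|),\\
P''&\ge c\,A(h)-C\,(|r|^2+\e^5)\,|J|^2,
\end{align*}
where $A(h)=\dist(h,\Lambda V)^2$ and $P''$ is the lower second derivative.
If $\cD=\cC$, $v\ne0$ and $\alpha=-\Lambda^*r$, we may take instead
\begin{equation}\label{Ah}
A(h)=\inf_{a\in\R,\ \zeta\in V}
\big\{\,|h-a\Lambda v-\Lambda\zeta|^2+\|\alpha\|\,\|\zeta\|^2\,\big\}.
\end{equation}
\end{Lemma}

\begin{proof}
The nearest point is characterized by $\alpha\ge0$ on $\cD$ and
$\alpha(v)=0$. By \ref{cone}.\eqref{c1}, $\|v\|\le C$. This
characterization and \eqref{LL} show that the vectors $r$ for two indices
differ by $O(\e^5)$.

Consider one term $P_i=\frac12\dist(\cdot,\Lambda_i\cD)^2$ in a frame
parallel along $b_s$. There the cone is constant, and the first two
derivatives of the Euclidean structure are $O(|J|)$ and $O(|J|^2)$. Write
the decomposition at time $s$ as $y+sh=\Lambda_iv_s+r+e_s$. Then
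$e_s=sh-\Lambda_i(v_s-v)=O(s)$ and
$\langle r,e_s\rangle=s\langle r,h\rangle+\alpha(v_s)$. Thus
$$
P_i(s)=P_i(0)+sP_i'(0)+\alpha(v_s)+\tfrac12|e_s|^2
+O\big(|s|\,|J|\,|r|\,|e_s|+s^2|J|^2|r|^2\big)+o(s^2),
$$
with $P_i'(0)=\langle r,h\rangle+O(|r|^2|J|)$. So
$P_i''\ge\frac12A_i-C|r|^2|J|^2$, where
$$
A_i=\liminf_{s\to0}\,s^{-2}\big(\alpha(v_s)+|e_s|^2\big).
$$
Clearly $A_i\ge\dist(h,\Lambda_iV)^2$ and
$\langle r,h\rangle^2\le|r|^2A_i$. The last inequality absorbs the cross
term in $(\chi_i^2P_i)''$, giving
$(\chi_i^2P_i)''\ge\frac14\chi_i^2A_i-C|r|^2|J|^2$. Finally, in the last
case, \ref{cone}.\eqref{c3} allows us to write $v_s-v=s(av+\zeta)$ with
$\alpha(v_s)\ge c\,s^2\|\alpha\|\,\|\zeta\|^2$.
\end{proof}

We shall use the functions $\Psi(w)$ and $\Phi(w\pm u)$, where $u\in E$.
We mollify them on $\{|w|=1\}$, keeping the symmetry $u\mapsto-u$, extend
them by homogeneity of degree 2, and keep their names. Mollification
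changes a $C^{1,1}$ function arbitrarily little in $C^1$. It preserves a
continuous lower bound for the second derivative up to an arbitrarily small
error. The bound \eqref{Ah} is continuous where $v\ne0$ and $\alpha\ne0$,
and will be used only there. So Lemma~\ref{dist} remains available, with an
additional error $\e^5|h|^2$ in the bound for $P''$.

Let $\psi=\Psi(w)/|w|^2$ and
$$
N=\{\,(b,w)\in\hN\;|\;\psi\le\e^4\,\}\,/\,(\R_+\times\Gamma).
$$

\begin{Lemma}\label{top}
For small $\e$, $N$ is a compact connected manifold with boundary and
$\pi_1(N)\cong\Gamma$.
\end{Lemma}

\begin{proof}
If $|w|=1$ and $\psi\le\e^4$, then $w=\Lambda f+O(\e^2)$ with $f\in\cK$.
The coordinates of $f$ near $g_i$ are close to those of a vector which has
its minimum there. So $f$ has a centre near $g_i$, and $(b,w)$ is
$O(\e^2)$-close to $(\Xi(f),\Lambda f)$. This gives compactness.

By a partition of unity we can choose such an $f\in\cK^\circ$ continuously
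in $(b,w)$. Put $\bar\Lambda=\sum\chi_i^2\Lambda_i$ and follow the straight
curve in the direction $\bar\Lambda f-w$ for $0\le s\le1$. At each of its
points the vector $r$ of Lemma~\ref{dist} satisfies
$\langle r,\Lambda f-w_s\rangle\le-|r|^2$. Hence
$\psi'\le-2\psi+O(\e^5)<0$ wherever $\psi\ge\e^4/2$. So $\e^4$ is a regular
value and the curve stays in $\{\psi\le\e^4\}$. It ends within $O(\e^{10})$
of $(\Xi(f),\bar\Lambda f)$. Thus the identity of $\{\psi\le\e^4\}/\R_+$ is
homotopic to a map which factors through the convex set $\cK^\circ$. This
$\Gamma$-covering of $N$ is therefore contractible.
\end{proof}

\subsection{The metric.}\quad

Let $U$ be a smooth convex function with $U(t)=t$ for $t\le\e^4/2$ and
$U(\e^4)\le2\e^4$. The slope $U'(\e^4)$ can be as large as we wish. For a
tangent vector $u\in E$ at $(b,w)\in\hN$ put
$$
\Theta=\Phi(w+u)+\Phi(w-u)+|w|^2\,U(\psi)+\e^2\big(\mu|u|^2-|w|^2\big),
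$$
where $\mu>0$ is fixed below. Over $N$, the function $\Theta$ is even in
$u$, has positive definite $\Theta_{uu}$, and is at most $-\frac12\e^2|w|^2$
at $u=0$. So the sets $\{\Theta\le0\}$ are the unit balls of a Finsler
metric, invariant under $\R_+\times\Gamma$. We give $N$ the quotient metric
$F$: the length of a vector is that of its shortest lift, which we call
{\it horizontal}. Horizontal lifts of geodesics are geodesics.

Let $|w|=1$ and $\Theta=0$. Write the nearest point decompositions as
$$
w\pm u=\Lambda v_\pm+r_\pm,\qquad w=\Lambda f+r_0,
\qquad v_\pm\in\cC,\quad f\in\cK .
$$
Then $|r_\pm|\le C\e$ and $|r_0|\le C\e^2$. The sum $v_+(g_i)+v_-(g_i)$ is
bounded, so \ref{cone}.\eqref{c1} gives $\|v_\pm\|\le C$ and $|u|\le C_0$,
with $C_0$ independent of $\mu$. For the same reason we may suppose that
$|\Lambda h|\le C_0$ whenever $f'\pm h\in\cC$ and $|\Lambda f'|\le2$. We fix
$\mu=1/(4C_0^2)$. Then $\Theta=0$ gives
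\begin{equation}\label{rr}
|r_+|^2+|r_-|^2\ge\tfrac54\,\e^2 .
\end{equation}

The momentum of $u$ is $p=\lambda\Theta_u$, where
$\lambda=1/(\Theta_u\cdot u)$. Put
$$
\theta=\lambda\,\e^2,\qquad
\bar\theta=\lambda\,\big(\e^2+U'(\psi)\,\psi\big),\qquad
\alpha_\pm=-\Lambda^*r_\pm .
$$
By convexity $\Theta_u\cdot u\ge\e^2/2$, so $\theta\le2$. We have
$p=\lambda(r_+-r_-)+O(\theta)$ and $\langle r_\pm,w\pm u\rangle=|r_\pm|^2$.
If $u$ is horizontal then $p\cdot w=0$. Together with $p\cdot u=1$ this
gives $\lambda\,\alpha_\pm(f)=\frac12+O(\theta)$. By
\ref{cone}.\eqref{c2}, $\alpha_\pm(f)$ is comparable to $\|\alpha_\pm\|$.
Hence, for some constant $\theta_0>0$,
\begin{equation}\label{mom}
|p|\le C\lambda\e,\qquad\|\Lambda^*p\|\le C,\qquad
\lambda\,\|\alpha_\pm\|\ge c\quad\text{if }\theta\le\theta_0 .
\end{equation}
Also $v_\pm\ne0$ if $\theta\le\theta_0$. Indeed $v_\pm=0$ would give
$w\mp u=2w+O(\e)$, and so $\lambda\,\alpha_\mp(f)=O(\theta)$.

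The next two lemmas say that $\bar\theta$ measures the failure of
convexity, and that it is small in the mean. We lift a geodesic of $N$ to
$\{|w|=1\}$, so that a field along it is a section $J$ of $E$ tangent to
this hypersurface.

\begin{Lemma}\label{second}
If $J$ is normal and vanishes at the endpoints, then
$$
I(J)\ge\int\big[\,c\,(|J|^2+|\nabla_tJ|^2)-C\,\bar\theta\,|J|^2\,\big]\,dt .
$$
\end{Lemma}

\begin{proof}
Vary the geodesic along the straight curves in the direction $J(t)$. Let
$u_s=\nabla_tw_s+\sigma_sw_s$ be the horizontal lift of the velocity, and
let $J'=\nabla_su_s$ at $s=0$. Since $\Omega$ and $\nabla\Omega$ annihilate
$\Lambda V$, and $\dist(w,\Lambda V)=O(\e^2)$, commuting derivatives gives
\begin{align*}
J'&=\nabla_tJ+\sigma'w+O(|J|),\\
\nabla_s^2u_s&=\sigma''w+2\sigma'J+2\,\Omega(\partial_sb,\partial_tb)J
+O(\e^2)\,|J|\,(|J|+|\nabla_tJ|).
\end{align*}
The differential of the function $|w|$ on $\hN$ is bounded, equals $1$ on
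$w$, and vanishes on $J(t)$ for all $t$. So it is $O(|J|)$ on $\nabla_tJ$,
and therefore $|\nabla_tJ|\le C(|J|+|J'|)$.

Since $J$ is normal, the first variation of the speed,
$\frac{d}{dt}(p\cdot J)$, vanishes. Hence $I(J)=\int\lambda\,\Theta''dt$,
where $\Theta''$ is the second derivative of $\Theta(b_s,w_s,u_s)$. By
Lemma~\ref{dist}, and because $U'\ge1$ and $U''\ge0$,
$$
\lambda\,\Theta''\ge c\,\big(S+\lambda\dist(J,\Lambda V)^2+\theta|J'|^2\big)
-C\bar\theta|J|^2+p\cdot\nabla_s^2u_s ,
$$
where $S=\lambda A(J+J')+\lambda A(J-J')$, the two terms being taken at
$w+u$ and $w-u$. We used that $\lambda U'\e^5\le\bar\theta$, as $U'=1$
unless $\psi\ge\e^4/2$. Now $p\cdot w=p\cdot J=0$, so
$$
|p\cdot\nabla^2_su_s|\le C\lambda\e\,|J|\dist(J,\Lambda V)
+C\e\,\theta\,|J|\,(|J|+|J'|).
$$
These terms can be absorbed, and we get
\begin{equation}\label{TT}
\lambda\,\Theta''\ge c\,(S+\theta|J'|^2)-C\bar\theta|J|^2 .
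\end{equation}
This is the required bound at the times when $\theta\ge\theta_0$.

Suppose that $\theta\le\theta_0$. By \eqref{Ah} and \eqref{mom},
$$
J\pm J'=a_\pm(w\pm u-r_\pm)+\Lambda\zeta_\pm+e_\pm,
\qquad\|\zeta_\pm\|^2+\lambda|e_\pm|^2\le CS .
$$
Here $\lambda\ge c/\e$, because $\|\alpha_\pm\|\le C\e$. Add the two
equations and apply $p$. By \eqref{mom} we have
$p\cdot r_\pm=O(\theta)$ and $p\cdot(\Lambda\zeta_\pm+e_\pm)=O(\sqrt S)$.
So
$$
|a_+-a_-|\le C\sqrt S+C\theta\,(|a_+|+|a_-|).
$$
Applying the differential of $|w|$ instead gives
$$
|a_++a_-|\le C|a_+-a_-|+C\sqrt S+C\e\,(|a_+|+|a_-|).
$$
If $\theta_0$ and $\e$ are small, then $|a_\pm|\le C\sqrt S$. Thus
$|J|^2+|J'|^2\le CS$, and \eqref{TT} again gives the bound.
\end{proof}

\begin{Lemma}\label{virial}
As $\e\to0$, the integral $\int\bar\theta\,dt$ tends to $0$, uniformly in
$U$ and over all geodesic segments in $N$ of length at most $1$.
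\end{Lemma}

\begin{proof}
It is enough to consider segments shorter than a small constant. Then one
index $i$ has $\chi_i^2\ge c$ along the segment, and the horizontal lift,
with $\nabla_tw=u$ and $|w(0)|=1$, has $|w|$ close to $1$. Take any
sequence of such segments with $\e\to0$. After translating and passing to a
subsequence, $i$ is fixed, $g_i=e$, and the lengths converge.

We have $w(t)=\Lambda f_\e(t)+O(\e^2)$, where $f_\e(t)$ lies in a fixed
compact subset of $\cK$. Each coordinate of $w$ is Lipschitz in $t$,
uniformly in $\e$. So along a subsequence $f_\e$ converges to a path $f_0$
in $\cK$, uniformly in each coordinate. By compactness the convergence is
uniform in norm. We extend $f_0$ by a constant beyond the limiting interval.

Integrate $\nabla_t(e^{\pm t}w)=\pm e^{\pm t}\Lambda v_\pm+O(\e)$ and take
weak limits. For $s<t$ we find that
$\pm[e^{\pm t}f_0(t)-e^{\pm s}f_0(s)]$ belongs to $\cC$ and has norm at
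most $C(t-s)$. Hence $f_0$ is Lipschitz. As $V$ is reflexive, $f_0$ is
differentiable almost everywhere, and $f_0\pm\dot f_0\in\cC$.

Put $\bar w=\Lambda f_0$ and $\bar u=\nabla_t\bar w=\Lambda\dot f_0$, and
consider the field $J=\bar w-w$. Then $|J|\to0$, and by \eqref{mom}
\begin{equation}\label{pJ}
p\cdot J=(\Lambda^*p)(f_0-f_\e)+O(\lambda\e^3)\longrightarrow0
\qquad\text{uniformly.}
\end{equation}
By the first variation formula, $\frac d{dt}(p\cdot J)=\lambda\Theta'$,
where $\Theta'$ is the derivative along the variation $J$. The velocity
varies by $\bar u-u+O(\e^2)$. So Lemma~\ref{dist} gives
\begin{multline*}
\Theta'=\sum_\pm\big\langle r_\pm,(\bar w\pm\bar u)-(w\pm u)\big\rangle
+U'\,\langle r_0,\bar w-w\rangle\\
+2\mu\e^2\langle u,\bar u-u\rangle+o\big(\e^2+U'\psi\big).
\end{multline*}
Since $\bar w\pm\bar u\in\Lambda\cC$, the sum is at most
$-|r_+|^2-|r_-|^2\le-\e^2$, by \eqref{rr}. Since $\bar w\in\Lambda\cK$, the
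second term is at most $-U'|r_0|^2$. The third is at most
$\frac12\mu\e^2|\bar u|^2\le\e^2/8$. Therefore
$\frac d{dt}(p\cdot J)\le-c\,\bar\theta$. Integrate and use \eqref{pJ}.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{TD}:}

Extend $J$ by zero. On each unit interval,
$\sup|J|^2\le C\int(|J|^2+|\nabla_tJ|^2)$. So Lemmas~\ref{second}
and~\ref{virial} show that, for a small $\e$, the metric $F$ is coercive
for every choice of $U$. Fix such an $\e$. By Lemma~\ref{top} it remains
to make $\partial N$ strictly convex.

The Lagrangian has the form $L(x,v,\tau)$ with $\tau=U(\psi(x))$, where $L$
is a smooth family which does not depend on $U$, and $L_\tau>0$. At a time
when $\psi=\e^4$ and $\dot\psi=0$, the Euler-Lagrange equation gives
$$
\ddot\psi=U'(\e^4)\,L_\tau\,L_{vv}^{-1}(d\psi,d\psi)+O_\e(1),
$$
with an error bounded independently of $U$. Choose $U'(\e^4)$ large.
\qed

\section{The Riemannian case.}

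In this section we prove Theorem~\ref{TE}. We write the Finsler
Hamiltonian as the maximum of a concave family of Riemannian ones, and turn
the parameter of the family into a coordinate of small mass.

\subsection{The metric.}\quad

Let $\bar H$ be the Hamiltonian of $L$. Coercivity and strict convexity of
the boundary persist under $C^2$-small perturbations
(Proposition~\ref{stab}). So by Proposition~\ref{approx} we may assume that
$$
\bar H=\tfrac12\,\big(q_0^m+\dots+q_k^m\big)^{1/m},
$$
where $m\ge2$, the $q_j(x,p)$ are positive definite quadratic forms in $p$,
and $k$ is any large integer. By H\"older's inequality, $\bar H$ is the
maximum of $\frac12\sum y_j^{1-1/m}q_j$ over the open simplex
$\{y_j>0,\ \sum y_j=1\}$. For $p\ne0$ the maximum is attained at a single
point $Y(x,p)$, and these points lie in a compact set.

Let $b(y)$ be a small multiple of $\sum1/y_j$, such that $b(Y)<\frac12$.
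Then $\cY=\{b\le1\}$ is a convex $k$-disc. Put
$$
H(x,y,p)=\tfrac12\sum y_j^{1-1/m}q_j(x,p)-\beta(b(y))\,|p|^2,
$$
where $\beta$ is convex, vanishes on $(-\infty,\frac12]$, and has $\beta(1)$
small and $\beta'(1)$ large. Then $H$ is positive definite in $p$, and
\begin{equation}\label{H}
\max_{y\in\cY}H=\bar H,\qquad H_{yy}\le-c\,|p|^2,\qquad
H_y\cdot\nabla b\le-c\,|p|^2\quad\text{on }\partial\cY .
\end{equation}
Let $L_0(x,y,v)$ be the Legendre transform of $H$ in $p$, so that
$\min_yL_0=L$. Let $\cQ^0(\xi,\dot\xi,\eta)$ be the second derivative of
$L_0$ along the variation $(\exp(s\xi),y+s\eta)$. The Hessian of $L_0$ in
$(v,y)$ is $H_{pp}^{-1}(\dot\xi-H_{py}\eta)^2-H_{yy}\eta^2$. Hence, for
bounded $\dot x$,
\begin{equation}\label{gard}
\cQ^0\ge c\,\big(|\dot\xi|^2+|\dot x|^2|\eta|^2\big)-C\,|\xi|^2 .
\end{equation}

Let $\kappa_0(s)=0$ for $s\le0$ and $\kappa_0'(s)=e^{-1/s}$ for $s>0$. For
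small $\mu>0$ put $\kappa(s)=\mu\,\kappa_0(s/\mu^3)$. For $s\le\mu^3$ we
have $\kappa\le\mu$ and $\kappa'^2\le\mu\kappa''$. Define
\begin{gather*}
\varphi(x,y)=\psi(x)+\mu\,b(y),\qquad
N_\mu=\{\varphi\le\mu^3,\ b\le1\},\\
L_\mu=L_0(x,y,\dot x)+\tfrac12\kappa(\varphi)\,|\dot x|^2
+\tfrac12\mu^2|\dot y|^2 .
\end{gather*}
This is the Lagrangian of a Riemannian metric. Along its geodesics let $p$
be the momentum of $x$, and let $\nu=\frac12\kappa'(\varphi)|\dot x|^2$. In
local coordinates,
\begin{equation}\label{eqs}
\begin{aligned}
\dot x&=H_p+O(\mu),&\qquad \mu^2\ddot y&=-H_y+\mu\nu\,\nabla b+O(\mu),\\
\dot p&=-H_x+\nu\,d\psi+O(\mu),& H+\tfrac12\mu^2|\dot y|^2&=\tfrac12+O(\mu).
\end{aligned}
\end{equation}
Pair $p$ with a vector field $X$ such that $d\psi(X)=1$ near $\partial N$.
The result is bounded, and its derivative is $\nu+O(1)$. So on intervals of
length at most $1$,
\begin{equation}\label{nu}
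\textstyle\int\nu\,dt\le C .
\end{equation}

\subsection{The slow behaviour.}\quad

\begin{Lemma}\label{slow}
Fix $\tau>0$, and consider the geodesics $[-\tau,\tau]\to N_\mu$. For small
$\mu$ they have $\varphi<0$ at time $0$. Moreover at time $0$, uniformly as
$\mu\to0$,
\begin{equation}\label{yY}
\mu\,\dot y\to0,\qquad y-Y(x,p)\to0 .
\end{equation}
\end{Lemma}

\begin{proof}
Take any sequence of such geodesics with $\mu\to0$. Call
$t\in(-\tau,\tau)$ {\it good} if the integral of $\nu$ over
$[t-\sqrt\mu,t+\sqrt\mu]$ tends to $0$. By \eqref{nu} this integral tends
to $0$ in $L^1$ as a function of $t$. So along a subsequence almost every
$t$ is good.

At a good time, by \eqref{eqs}, any limit of the paths
$s\mapsto y(t+\mu s)$ is a solution $\R\to\cY$ of
$$
y''=-H_y(x_0,y,p_0),\qquad H+\tfrac12|y'|^2=\tfrac12,
$$
with $x_0$, $p_0$ constant. If $p_0=0$ it is a line traversed at unit
speed, which is impossible. So $p_0\ne0$, and by \eqref{H} the function
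$z=|y-Y(x_0,p_0)|^2$ satisfies $z''\ge cz$. Being bounded, $z$ vanishes.
Thus \eqref{yY} holds at good times.

By \eqref{nu}, $p$ has uniformly bounded variation. Along a subsequence $x$
converges uniformly and $p$ pointwise. The limit has $\psi(x)\le0$ and
$\bar H=\frac12$ almost everywhere, and
$$
\dot x=\bar H_p,\qquad dp=-\bar H_x\,dt+d\psi\;d\mathfrak m,
$$
where $\mathfrak m$ is a non-negative measure supported on
$\{\psi(x)=0\}$. Adding a positive multiple of $d\psi$ to $p$ increases
$d\psi\cdot\bar H_p$, and $\psi$ is strictly convex along the geodesics
near $\partial N$. So $\psi(x(t))$ is strictly convex near any of its zeros.
Since $\psi\le0$, it has no zero in $(-\tau,\tau)$. Hence $\varphi<0$ on a
fixed interval about $0$ for the late terms of the subsequence, and $t=0$
is good.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{TE}:}

We first check that both faces of $N_\mu$ are strictly convex. On
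$\{b=1\}$, \eqref{H} gives $\mu^2\ddot b\ge c\,(\mu^2|\dot y|^2+|\dot x|^2)$.
On $\{\varphi=\mu^3\}$ we have $\nu\ge c\,|\dot x|^2/\mu^2$. If also
$\dot\varphi=0$, the Euler-Lagrange equations give
$$
\ddot\psi\ge c\,\nu-C|\dot x|^2-C|\dot x|\,|\dot y|,
\qquad
\mu\,\ddot b\ge c\,\mu\,|\dot y|^2-C|\dot x|^2/\mu .
$$
Their sum is positive for small $\mu$. For large $s$, the domain
$\{e^{s(\varphi-\mu^3)}+e^{s(b-1)}\le1\}\subset N_\mu$ is then a strictly
convex rounding of $N\times\cY$.

It remains to prove that $L_\mu$ is coercive on $N_\mu$. Let $(\xi,\eta)$ be
a normal field along a geodesic $[0,T]\to N_\mu$, vanishing at the
endpoints. Write $\varphi_1=d\varphi(\xi,\eta)$. Since $b$ is convex, the
second derivative of $\frac12\kappa(\varphi)|\dot x|^2$ along the variation
is at least
$$
\tfrac12\kappa''\varphi_1^2|\dot x|^2-2\kappa'|\varphi_1|\,|\dot x|\,|\dot\xi|
-C(\nu+\mu)|\xi|^2\ \ge\ -2\mu|\dot\xi|^2-C(\nu+\mu)|\xi|^2 .
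$$
Consider an interval of length at most $\tau$ which has $0$ or $T$ as an
endpoint. There $\sup|\xi|^2\le\tau\int|\dot\xi|^2$. By \eqref{gard} and
\eqref{nu}, its contribution to the index form is at least
\begin{equation}\label{ends}
\int\big(c\,|\dot\xi|^2+\mu^2|\dot\eta|^2\big)\,dt
+\Big(\frac c\tau-C\Big)\sup|\xi|^2 .
\end{equation}
For small $\tau$ this settles the case $T\le2\tau$.

On $[\tau,T-\tau]$, Lemma~\ref{slow} shows that $\kappa(\varphi)$ vanishes
near the geodesic and that \eqref{yY} holds. By \eqref{eqs} and Gronwall's
inequality, $x(t)$ satisfies the hypothesis of Proposition~\ref{stab} when
$\mu$ is small. When $y=Y$, the minimum of $\cQ^0$ over $\eta$ is
$\cQ_{(x,\dot x)}$. So by \eqref{gard} and continuity,
$\cQ^0\ge\cQ_{(x,\dot x)}-o(1)(|\xi|^2+|\dot\xi|^2)$. Combine
\eqref{free} with a small multiple of \eqref{gard}. We get
$$
\int_\tau^{T-\tau}\!\!\big[\cQ^0+(p\cdot\xi)^2\big]\,dt
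\ge c\int_\tau^{T-\tau}\!\!\big(|\xi|^2+|\dot\xi|^2+|\eta|^2\big)\,dt
-C\big(|\xi(\tau)|^2+|\xi(T-\tau)|^2\big),
$$
with constants independent of $\tau$ and $\mu$. As the field is normal,
$(p\cdot\xi)^2=(\mu^2\dot y\cdot\eta)^2\le\mu^2|\eta|^2$.

Choose $\tau$ so small that \eqref{ends} absorbs the boundary terms, and
then choose $\mu$. The index form then bounds $\|\xi\|_{H^1}^2$,
$\int_0^T|\dot\eta|^2$ and $\int_\tau^{T-\tau}|\eta|^2$. It therefore bounds
the square of the $H^1$ norm of $(\xi,\eta)$.
\qed

\section{Hyperbolicity.}

We use the following criterion, due to Eberlein~\cite{Eb} for the whole
unit tangent bundle. We quote it from~\cite[Theorem~C]{CO}: a compact
invariant set without conjugate points is hyperbolic if and only if, at
each of its points, the two Green bundles meet only in the flow direction.
The next proof is the argument for Theorem~A of~\cite{CO}.

\begin{Proposition}\label{hyp}
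A coercive Riemannian metric has no conjugate points, and its trapped set
is hyperbolic.
\end{Proposition}

\begin{proof}
A Jacobi field which vanishes at two times is normal and has $I=0$. So it
is zero. Let $\gamma$ be trapped and $h\perp\dot\gamma(0)$. Let $\xi_T$ be
the field on $[-T,T]$ which is Jacobi on both halves, equals $h$ at $0$ and
vanishes at $\pm T$. Then
$$
\big\langle\dot\xi_T(0^-)-\dot\xi_T(0^+),h\big\rangle=I(\xi_T)
\ge a\,\|\xi_T\|^2_{H^1}\ge a\,|h|^2 .
$$
As $T\to\infty$ the two derivatives converge to the values at $h$ of the
operators whose graphs are the Green bundles. So these operators differ at
every $h\ne0$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{TA}:}

Apply Theorem~\ref{TD}, Theorem~\ref{TE} and Proposition~\ref{hyp}.
\qed
\medskip

To obtain a closed manifold we need the following result.

\begin{Thm}[Ontaneda]\label{ont}
Let $S$ be a closed connected manifold which bounds a compact manifold, and
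suppose that the Whitehead group of $\pi_1(S)$ vanishes. Let $h$ be a
Riemannian metric on $S$ and let $t_0>0$. There is a compact Riemannian
manifold $W$, with sectional curvature at most $-\frac12$, whose boundary
has a collar isometric to $([t_1,t_1+1]\times S,\ dt^2+e^{2t}h)$, where
$t_1\ge t_0$ and $\partial W=\{t_1\}\times S$.
\end{Thm}

The manifold $W$ is the Riemannian hyperbolization of a manifold with one
cone point, with a ball about that point removed~\cite[\S\S8.5, 11]{On}.
This is the part of the proof of Theorem~A of~\cite{On} which does not use
that $S$ is almost flat. The construction is applied to other $S$
in~\cite{Bel,NP}.

\begin{Proposition}\label{close}
Let $N$ be a compact domain with strictly convex boundary, for a Riemannian
metric which is coercive on a neighbourhood of $N$. If $S=\partial N$
satisfies the hypotheses of Theorem~\ref{ont}, then $N$ is isometric to a
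domain in a closed connected coercive Riemannian manifold.
\end{Proposition}

\begin{proof}
Just outside $N$ the metric is $dr^2+h_r$, with $\partial_rh_r>0$. Extend
$h_r$ to all $r\ge0$ so that $\partial_rh_r\ge0$, and $h_r=h$ for large
$r$. Let $K$ be large and $0<\delta<1/K$. Choose a convex function $\rho$
which equals $1$ for $r\le0$ and is a multiple of $e^{Kr}$ for
$r\ge\delta$. Attach $[0,\infty)\times S$ to $N$, with the metric
$dr^2+\rho^2h_r$.

The levels of $r$ have shape operator $\rho'/\rho+A$, where $A\ge0$ and its
derivatives are bounded independently of $K$ and $\delta$. By the Riccati,
Gauss and Codazzi equations, the sectional curvatures are at most
$$
C-\min\{\rho''/\rho,\ (\rho'/\rho)^2\}.
$$
So they are at most $C$ everywhere, and at most $-K^2/2$ for $r\ge\delta$.
Cut at a suitable $r\ge2$ and attach the manifold $W$ of
Theorem~\ref{ont}, with its metric multiplied by $K^{-2}$. Let $M$ be the
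component of the result which contains $N$.

Let $\xi$ be a compactly supported normal field along a complete geodesic
of $M$. The function $r$ is convex on the collar, and
$\ddot r\ge c\,(1-\dot r^2)$ for $0\le r\le\delta$. Hence each visit to
$N\cup\{r\le\delta\}$ consists of at most one segment in $N$ and at most
two segments of length $O(\sqrt\delta)$. Between two visits there is an
interval of length at least $1$, on which the curvature is at most
$-K^2/2$.

Such an interval $[t,t']$ contributes to $I(\xi)$ at least
$$
\tfrac12\|\xi\|^2_{H^1[t,t']}+cK\big(|\xi(t)|^2+|\xi(t')|^2\big).
$$
The segments in $N$ satisfy \eqref{free}. On a short segment the curvature
is at most $C$, and
$\sup|\xi|^2\le2|\xi(t)|^2+C\sqrt\delta\int|\dot\xi|^2$, where $t$ is an
endpoint with $r=\delta$. If $K$ is large, and so $\delta$ is small, all
the negative terms are absorbed.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{TB}:}

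Take $k\ge3$ in Theorem~\ref{TE}. Then the boundary of the resulting
manifold $N$ is connected and has fundamental group $\Gamma$. The Whitehead
group of a torsion-free hyperbolic group vanishes~\cite{BLR}. By
Propositions~\ref{close} and~\ref{hyp}, after shrinking it slightly, $N$ is
a domain in a closed Anosov manifold $M$ without conjugate points.

Since $\partial N$ is strictly convex, every homotopy class of paths in $N$
contains a geodesic. Its lift minimizes length in the universal cover of
$M$. So the map between the universal covers preserves distances, and
$\Gamma$ is a quasiconvex subgroup of $\pi_1(M)$.

Conversely, the fundamental group of a closed Anosov manifold is
torsion-free and hyperbolic~\cite{Kl,Ru}, and so are its quasiconvex
subgroups.
\qed
\medskip

\noindent{\bf Proof of Corollary~\ref{CC}:}

Apply Theorem~\ref{TB} to a non-trivial $\Gamma$ which fixes a point in
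each of its isometric actions on Hadamard manifolds. Its subgroups of
finite index have the same property, because an action of such a subgroup
on $X$ induces an action of $\Gamma$ on a finite power of $X$. So no
subgroup of finite index in $\pi_1(M)$ acts freely and isometrically on a
Hadamard manifold.
\qed

\appendix

\section{Approximation of Finsler norms.}

\begin{Proposition}\label{approx}
Let $F^*$ be the dual norm of a Finsler metric on a compact $n$-manifold.
On the unit cotangent bundle, $(F^*)^2$ is a $C^2$ limit of functions
$(q_0^m+\dots+q_k^m)^{1/m}$, where the $q_j$ are smooth positive definite
quadratic forms. For a given accuracy, $k$ can be any large integer.
\end{Proposition}

\begin{proof}
Let $B_x$ be the unit ball of $F$ at $x$. Slicing it by the hyperplanes
$p\cdot v=s\,F^*(x,p)$ gives
$$
\int_{B_x}(p\cdot v)^{2m}\,dv
=F^*(x,p)^{2m}\int_{-1}^1s^{2m}(1-s^2)^{\frac{n-1}2}\varrho(x,p,s)\,ds .
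$$
The function $\varrho$ is smooth and positive for $|s|\le1$. At $s=\pm1$
this follows from the Morse lemma with parameters, since $\partial B_x$ has
positive curvature. Let $c_m$ be the last integral with $\varrho$ replaced
by $1$. Divided by $c_m$, that integral is an average of $\varrho$. So it is
bounded in $C^2$ and bounded below, uniformly in $m$, and its $m$-th root
tends to $1$ in $C^2$.

Fix a large $m$. By local trivializations, a partition of unity of the form
$\sum\chi_i^{2m}=1$ and Riemann sums,
$c_m^{-1}\int_{B_x}(p\cdot v)^{2m}dv$ is a $C^2$ limit of finite sums
$\sum_j(p\cdot X_j)^{2m}$, where the $X_j$ are smooth vector fields. We may
add any number of zero fields. Take $q_j=(p\cdot X_j)^2+\e|p|^2$, with $\e$
small.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} R.~Assouline and M.~Mazzucchelli, \emph{Klingenberg's theorem
on Anosov geodesic flows}, arXiv:2608.09668.

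\bibitem{BCL} K.~Ball, E.~Carlen and E.~Lieb, \emph{Sharp uniform convexity
and smoothness inequalities for trace norms}, Invent. Math. \textbf{115}
(1994).

\bibitem{BLR} A.~Bartels, W.~L\"uck and H.~Reich, \emph{The $K$-theoretic
Farrell-Jones conjecture for hyperbolic groups}, Invent. Math.
\textbf{172} (2008).

\bibitem{Bel} I.~Belegradek, \emph{An assortment of negatively curved
ends}, J. Topol. Anal. \textbf{5} (2013).

\bibitem{Be} Y.~Benoist, \emph{Convexes divisibles I}, Algebraic groups and
arithmetic, Tata Inst. Fund. Res., 2004.

\bibitem{BHM} S.~Blach\`ere, P.~Ha\"{\i}ssinsky and P.~Mathieu,
\emph{Harmonic measures versus quasiconformal measures for hyperbolic
groups}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{44} (2011).

\bibitem{BP} M.~Bourdon and H.~Pajot, \emph{Cohomologie $\ell_p$ et espaces
de Besov}, J. Reine Angew. Math. \textbf{558} (2003).

\bibitem{BM} K.~Burns and V.~Matveev, \emph{Open problems and questions
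about geodesics}, arXiv:1308.5417.

\bibitem{CEG} D.~Chen, A.~Erchenko and A.~Gogolev, \emph{Riemannian Anosov
extension and applications}, J. \'Ec. polytech. Math. \textbf{10} (2023),
945--987.

\bibitem{CO} G.~Contreras and D.~Offin, \emph{Minimization and
hyperbolicity}, arXiv preprint, 2024.

\bibitem{DGK} J.~Danciger, F.~Gu\'eritaud and F.~Kassel, \emph{Convex
cocompact actions in real projective geometry}, Ann. Sci. \'Ec. Norm.
Sup\'er. \textbf{57} (2024).

\bibitem{DL} D.~Descombes and U.~Lang, \emph{Convex geodesic bicombings and
hyperbolicity}, Geom. Dedicata \textbf{177} (2015).

\bibitem{Eb} P.~Eberlein, \emph{When is a geodesic flow of Anosov type? I},
J. Differential Geom. \textbf{8} (1973).

\bibitem{Gr} M.~Gromov, \emph{Random walk in random groups}, Geom. Funct.
Anal. \textbf{13} (2003).

\bibitem{GB} Y.~Guedes Bonthonneau, \emph{Extending a result of Chen,
Erchenko and Gogolev}, Ann. H. Lebesgue \textbf{9} (2026), 299--319.

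\bibitem{Gu} R.~Gulliver, \emph{On the variety of manifolds without
conjugate points}, Trans. Amer. Math. Soc. \textbf{210} (1975).

\bibitem{Kl} W.~Klingenberg, \emph{Riemannian manifolds with geodesic flow
of Anosov type}, Ann. of Math. \textbf{99} (1974), 1--13.

\bibitem{Mi} I.~Mineyev, \emph{Flows and joins of metric spaces}, Geom.
Topol. \textbf{9} (2005).

\bibitem{NS} A.~Naor and L.~Silberman, \emph{Poincar\'e inequalities,
embeddings, and wild groups}, Compos. Math. \textbf{147} (2011).

\bibitem{NP} T.~T. Nguyen Phan, \emph{Nonpositively curved manifolds
containing a prescribed nonpositively curved hypersurface},
arXiv:1206.0098.

\bibitem{NSp} B.~Nica and J.~\v Spakula, \emph{Strong hyperbolicity},
Groups Geom. Dyn. \textbf{10} (2016).

\bibitem{On} P.~Ontaneda, \emph{Riemannian hyperbolization}, Publ. Math.
IH\'ES \textbf{131} (2020), 1--72. Section numbers refer to
arXiv:1406.1730.

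\bibitem{OA} OpenAI, \emph{A three-manifold without conjugate points and
without a nonpositively curved metric}, preprint, 2026,
github.com/openai/math.

\bibitem{Ru} R.~Ruggiero, \emph{Expansive dynamics and hyperbolic
geometry}, Bol. Soc. Brasil. Mat. \textbf{25} (1994).

\bibitem{Yu} G.~Yu, \emph{Hyperbolic groups admit proper affine isometric
actions on $\ell^p$-spaces}, Geom. Funct. Anal. \textbf{15} (2005).

\end{thebibliography}

\end{document}
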